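\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{theointro}{Theorem}
\newtheorem{corointro}[theointro]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{remas}{Remarks}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\CAT}{\operatorname{CAT}}

\begin{document}
\title[Linear hyperbolic Kazhdan groups]{Linear representations for some hyperbolic Kazhdan groups acting on $A_2$-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ we construct infinite hyperbolic groups with property (T) that are linear over $\FF_p[s,t]$, hence residually finite. They are triangles of finite solvable groups, and act geometrically on $\CAT(-1)$ complexes of dimension two. To our knowledge they are the first infinite hyperbolic Kazhdan groups known to be linear, or residually finite, apart from those commensurable with lattices in rank one Lie groups. Faithfulness is proved by computing a non-Archimedean length along weak geodesics of the complex, following an idea of Parreau.
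\end{abstract}
\maketitle

\section*{Introduction}

A first question about a hyperbolic group is whether it is linear, or at least residually finite. For cubulated hyperbolic groups the answer is positive, by Agol \cite{Agol} and Haglund--Wise \cite{HW}. Infinite groups with Kazhdan's property (T) are never cubulated, and much less is known about them. Cocompact lattices of $\Sp(n,1)$, $n\ge2$, and of $F_4^{-20}$ are hyperbolic, Kazhdan and linear. By superrigidity \cite{Cor,GS}, their representations in positive characteristic have finite image, and some of their hyperbolic quotients are not linear \cite{Kap}.

The other main source of examples is the spectral criterion of \.Zuk \cite{Zuk} and Ballmann--\'Swi\k{a}tkowski \cite{BS} for groups acting on $2$-complexes. It applies to random groups, and to triangles of finite groups such as those studied by Ershov--Jaikin-Zapirain \cite{EJ}, Lubotzky--Manning--Wilton \cite{LMW} and Caprace--Conder--Kaluba--Witzel \cite{CCKW}. The closest earlier results are in \cite{CCKW} and in Caprace--Kassabov \cite{CK}. They show that some of these hyperbolic Kazhdan groups have finite simple quotients of arbitrarily large rank, but leave their residual finiteness open. It is natural to ask:

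\begin{quote}
\emph{Is there an infinite hyperbolic Kazhdan group that is linear, or merely residually finite, and is not commensurable with one of the above lattices? Can it have dimension two? Can it be linear in positive characteristic?}
\end{quote}

We answer these three questions positively. The starting point is the work of Parreau \cite{Par} on surface groups acting on $A_2$-buildings. She proves that a representation over an ultrametric field is faithful by showing that a polyhedral distance in the building can be read on an explicit $A_2$-complex. The geodesics of this distance are not unique, and local geodesics need not be global ones. Her local-to-global criterion therefore asks for opposition at each vertex, and for a further condition along singular segments. We carry out this programme for a thick $A_2$-complex, and design the representation so that opposition at the vertices is enough.

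Here are the groups. Throughout, $q\ge1024$ is a power of a prime $p$. Put $K=\FF_{q^2}$, $\bar z=z^q$ and $C=\{\lambda\in K:\lambda\bar\lambda=1\}$. Let $U$ be the set $C\times C\times K\times K$ with the group law
\[
(\lambda,\mu,z_1,z_2)(\lambda',\mu',z_1',z_2')
=(\lambda\lambda',\ \mu\mu',\ z_1+\lambda\mu z_1',\ z_2+\lambda\bar\mu z_2').
\]
It contains two copies $A=\alpha(C)$ and $B=\beta(C)$ of $C$, where
\[
\alpha(\lambda)=(\lambda,1,0,0),\qquad \beta(\mu)=(1,\mu,1-\mu,1-\bar\mu).
\]
The elements of $\ZZ/3$ will be called \emph{letters}. For each letter $a$ let $A_a=\{x_a(\lambda)\}$ be a copy of $C$. The group $\Gamma_q$ is the quotient of $G=A_0*A_1*A_2$ obtained by imposing on the $x_a(\lambda)$ and $x_{a+1}(\mu)$, for each $a$, all relations satisfied in $U$ by the $\alpha(\lambda)$ and $\beta(\mu)$.

\begin{theointro}\label{main}
Let $k=\FF_{q^{14}}$.
\begin{enumerate}
\item The group $\Gamma_q$ is infinite, hyperbolic and has property (T). It acts properly and cocompactly on a $2$-dimensional $\CAT(-1)$ simplicial complex $X$.
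\item There is a faithful representation $\rho:\Gamma_q\to\GL_N(k[s,t])$ with $N\le90$. In particular $\Gamma_q$ is linear over $\FF_p[s,t]$.
\end{enumerate}
\end{theointro}

\begin{corointro}\label{coro}
The following assertions hold.
\begin{enumerate}
\item The group $\Gamma_q$ is residually finite, and virtually residually $p$.
\item It has a finite index subgroup that is the fundamental group of a compact, locally $\CAT(-1)$ complex of dimension two. It is not commensurable with a lattice of $\Sp(n,1)$ or $F_4^{-20}$.
\item The complex $X$ covers finite simplicial complexes of arbitrarily large injectivity radius. Their vertex links have girth at least $8$ and second normalized eigenvalue $O(q^{-1/8})$.
\end{enumerate}
\end{corointro}

Faithfulness comes with a metric statement. Let $d$ be the combinatorial distance in the $1$-skeleton of $X$, and let $\deg_t$ denote the largest degree in $t$ of an entry of a matrix.

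\begin{theointro}\label{metric}
Let $v$ be a vertex of the base triangle of $X$. For all $\gamma\in\Gamma_q$,
\[
d(v,\gamma v)-6\ \le\ \deg_t\rho(\gamma)\ \le\ 4\,d(v,\gamma v)+4 .
\]
Hence the orbit maps of $\Gamma_q$ in the Euclidean building of $\operatorname{PGL}_N$ over $k(s)((1/t))$ are quasi-isometric embeddings.
\end{theointro}

\begin{remas}
(1) Tsouvalas \cite{Tso} obtained such embeddings, over discretely valued fields, for hyperbolic doubles of free groups. Those groups do not have property (T). Our residue field $k(s)$ is infinite, and we make no claim about discreteness over local fields.

(2) We do not know whether $\Gamma_q$ is linear in characteristic zero. It is thus a candidate for a linear hyperbolic group that embeds in no compact Lie group. Douba and Tsouvalas \cite{DT} remark that they know of no such group.

(3) The theorem does not cover the particular groups of \cite{CCKW}. Our edge groups are anisotropic tori rather than root groups, and this is essential in Proposition \ref{tests}.
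\end{remas}

The coefficients of $\rho$ are weighted counts of subwords, as in the Magnus expansion, and the subwords are selected by a weighted automaton in the sense of Sch\"utzenberger. These two ideas are classical. Here the automaton has twelve states. It reads the letters in either cyclic order, and may pass from one order to the other; this freedom replaces Parreau's condition on singular segments. One difficulty is to make the counts compatible with the relations of $U$. The other is to exclude cancellation where geodesics are not unique, and this is the only role of the variable $s$.

In Section \ref{s1} we study $U$ and construct functions detecting opposition in its coset graph. Section \ref{s2} introduces $X$, its weak geodesics and their length. The representation is built in Section \ref{s3}. In Section \ref{s4} we show that the degree in $t$ computes the length, and deduce the two theorems. Corollary \ref{coro} is proved in Section \ref{s5}.

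\section{Geometric preliminaries}\label{s1}

\subsection{The vertex group}
The map
\[
(\lambda,\mu,z_1,z_2)\longmapsto(\mu,\ \lambda,\ 1-\lambda\mu-z_1,\ 1-\bar\lambda\mu-\bar z_2)
\]
is an automorphism of $U$ exchanging $\alpha(\lambda)$ and $\beta(\lambda)$. So the roles of $A$ and $B$ are symmetric. Direct computation gives
\begin{align}
BA&=\{(\lambda,\mu,1-\mu,1-\bar\mu):\lambda,\mu\in C\},\label{BA}\\
ABA&=\{(\lambda,\mu,\nu(1-\mu),\nu(1-\bar\mu)):\lambda,\mu,\nu\in C\}.\label{ABA}
\end{align}

Let $y_1,\dots,y_M\in A\cup B$ have product $u=(\lambda,\mu,z_1,z_2)$. Write $\lambda_{<m}$ for the first coordinate of $y_1\cdots y_{m-1}$, write $\mu_{\ge m}$ for the second coordinate of $y_m\cdots y_M$, and so on. A function $C\to k$ has \emph{degree one} if it is a linear combination of $\lambda^{-1}$, $1$ and $\lambda$.

\begin{lemm}\label{J}
If $f$ and $f'$ have degree one, then
\[
J(f,f')=\sum_{m=1}^M f(\lambda_{<m})\big(f'(\mu_{\ge m})-f'(\mu_{>m})\big)
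\]
depends only on $u$. Writing $J_{ij}=J(\lambda^i,\mu^j)$, we have
\[
J_{i,0}=0,\quad J_{0,j}=\mu^j-1,\quad J_{1,1}=\mu z_2,\quad J_{1,-1}=\bar\mu z_1,\quad J_{-i,-j}=\overline{J_{ij}} .
\]
\end{lemm}

\begin{proof}
The group law gives $z_1=\sum_m\lambda_{<m}(\mu_{<m}-\mu_{\le m})$ and $z_2=\sum_m\lambda_{<m}(\bar\mu_{<m}-\bar\mu_{\le m})$. Now use $\mu_{\ge m}=\mu\bar\mu_{<m}$ and $\mu_{>m}=\mu\bar\mu_{\le m}$. The sum $J_{0,j}$ telescopes.
\end{proof}

\subsection{Opposition functions}
Fix $\theta$ with $k=K(\theta)$; it has degree $7$ over $K$. For $a\in\{0,1,2\}$ put $\theta_a=\theta^{2^a}$ and
\[
f_a(\lambda)=(\lambda-1)+\theta_a(\bar\lambda-1).
\]
Define $\tau=\tau_1+\theta\tau_2+\theta^2\tau_3:U\to k$, where
\begin{gather*}
\tau_1=z_1\bar z_1-(1-\mu)(1-\bar\mu),\qquad
\tau_2=z_2\bar z_2-(1-\mu)(1-\bar\mu),\\
\tau_3=\bar\mu\big(z_1\bar z_2-(1-\mu)^2\big).
\end{gather*}

\begin{prop}\label{tests}
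\begin{enumerate}
\item $f_a(\lambda)=0$ if and only if $\lambda=1$.
\item For $a\ne b$, the function $J(f_a,f_b)$ on $U$ has zero set $BA$.
\item The function $\tau$ is left and right $A$-invariant, and its zero set is $ABA$.
\item For each $u\in U$, the functions $\nu\mapsto\tau(u\beta(\nu))$ and $\nu\mapsto\tau(\beta(\nu)u)$ have degree one.
\item The constants and the functions $u'\mapsto\tau(uu')$, $u\in U$, span a space of dimension at most $12$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) holds because $\theta_a\notin K$.

(2) The elements $1,\theta_b,\theta_a,\theta_a\theta_b$ are linearly independent over $K$. By Lemma \ref{J}, the coefficients of the first two in $J(f_a,f_b)$ are $\mu(z_2-1+\bar\mu)$ and $\bar\mu(z_1-1+\mu)$. The other two coefficients are their conjugates. Compare with \eqref{BA}.

(3) Right multiplication by $\alpha(\nu)$ does not change $\mu,z_1,z_2$. Left multiplication fixes $\mu$ and multiplies $z_1$ and $z_2$ by $\nu$. This gives the invariance, and $\tau$ vanishes on $ABA$ by \eqref{ABA}. Conversely let $\tau(u)=0$, so that $\tau_1=\tau_2=\tau_3=0$. If $\mu=1$, then $z_1\bar z_1=z_2\bar z_2=0$, hence $z_1=z_2=0$. If $\mu\ne1$, then $\tau_1=0$ gives $z_1=\nu(1-\mu)$ with $\nu\in C$, and $\tau_3=0$ gives $z_2=\nu(1-\bar\mu)$.

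(4) Multiply $u$ by $\beta(\nu)$ on either side. The new $z_1$ and $\bar z_2$ are affine functions of $\nu$, their conjugates are affine functions of $\nu^{-1}$, and $\mu$ becomes $\mu\nu$.

(5) All these functions are combinations of the following functions of $u'$:
\[
1,\ \mu,\ \bar\mu,\ z_1,\ \bar z_1,\ z_1\bar z_1,\ z_2,\ \bar z_2,\ z_2\bar z_2,\ \bar\mu z_1,\ \bar\mu\bar z_2,\ \bar\mu z_1\bar z_2 .\qedhere
\]
\end{proof}

\subsection{The coset graph}
Let $\mathcal L$ be the bipartite graph with vertex set $U/A\sqcup U/B$, and with one edge joining $uA$ to $uB$ for each $u\in U$. It is regular of valence $Q=q+1$.

\begin{prop}\label{link}
\begin{enumerate}
\item If $\lambda,\mu,\nu\ne1$, then $\beta(\mu)\alpha(\lambda)\beta(\nu)\notin ABA$. The graph $\mathcal L$ has girth at least $8$.
\item The graph $\mathcal L$ is connected, so $A$ and $B$ generate $U$. The second eigenvalue $\kappa$ of its normalized adjacency operator satisfies
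\[
\kappa^2\le 2/Q+(3/Q)^{1/4}<1/4 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{ABA}, the function (third coordinate) $+$ (second coordinate) $\times$ (fourth coordinate) vanishes on $ABA$. Its value at $\beta(\mu)\alpha(\lambda)\beta(\nu)$ is
\[
1-\mu+\lambda\mu(1-\nu)+\mu\nu\big(1-\bar\mu+\lambda\bar\mu(1-\bar\nu)\big)=(1-\lambda)(1-\mu)(1-\nu).
\]
This proves the first assertion, which excludes cycles of length $6$. Cycles of length $4$ and $2$ are excluded by \eqref{BA} and by $A\cap B=1$.

(2) The nonzero eigenvalues are, up to sign, the singular values of $P_AP_B$, where $P_A$ and $P_B$ are the projections of $\ell^2(U)$ on the right $A$-invariant and right $B$-invariant functions. Let $U_0\cong K^2$ be the normal subgroup $\{\lambda=\mu=1\}$. For a character $\psi$ of $U_0$, let $H_\psi$ be the space of functions with $f(u_0u)=\psi(u_0)f(u)$ for $u_0\in U_0$. Then $\ell^2(U)=\bigoplus H_\psi$, and both projections preserve each $H_\psi$.

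The $A$-invariant part of $H_\psi$ has an orthonormal basis of functions supported on the sets $U_0\beta(\mu)A$. The $B$-invariant part has one supported on the sets $U_0\alpha(\lambda)B$. The element $\beta(\mu)\alpha(\lambda)\beta(\mu)^{-1}\alpha(\lambda)^{-1}$ of $U_0$ is $\big((1-\lambda)(1-\mu),(1-\lambda)(1-\bar\mu)\big)$. So, up to complex conjugation, the inner products of the two bases form the matrix
\[
M_{\lambda\mu}=Q^{-1}\chi\big(\Tr((1-\lambda)\Lambda(1-\mu))\big).
\]
Here $\chi$ is a fixed nontrivial additive character of $\FF_q$, $\Tr$ is the trace $K\to\FF_q$, and $\Lambda(y)=\xi y+\xi'\bar y$ when $\psi(z_1,z_2)=\chi(\Tr(\xi z_1+\xi'z_2))$. For $\psi=1$ the singular values are $1,0,\dots,0$.

Let $\psi\ne1$, so that $\Lambda$ is a nonzero $\FF_q$-linear map. The entries of $M^*M$ have modulus $Q^{-2}|S(\Lambda(\mu-\mu'))|$, where $S(y)=\sum_{\lambda\in C}\chi(\Tr(\lambda y))$. We bound $S$ by Kloosterman's fourth moment argument. For $c\ne0$, the equation $\lambda+\lambda'=c$ has at most two solutions in $C^2$, because it implies $\bar c\lambda^2-c\bar c\lambda+c=0$. For $c=0$ it has $Q$ solutions. Hence $\sum_y|S(y)|^4\le3q^2Q^2$. As $S$ is constant on $C$-orbits, $|S(y)|^4\le3Q^3$ for $y\ne0$.

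An affine $\FF_q$-line meets $C$ in at most two points. So for each $\mu$ there are at most two $\mu'$ with $\Lambda(\mu-\mu')=0$. The row sums of $M^*M$ give $\|M\|^2\le2/Q+(3/Q)^{1/4}$, which is less than $1/4$ for $Q\ge1025$.
\end{proof}

\section{The $A_2$-complex $X$ associated with $q$}\label{s2}

\subsection{Construction}
Write $\Gamma=\Gamma_q$. It is the colimit of a triangle of groups with trivial face group, edge groups $A_a$, and three vertex groups isomorphic to $U$. The three coset graphs have girth at least $8$. The Gersten--Stallings theorem (\cite{Sta}, \cite[II.12.28]{BH}) therefore gives the following.

The vertex groups embed in $\Gamma$. For $\{a,b,c\}=\ZZ/3$ we write $G_c=\langle A_a,A_b\rangle$; it is identified with $U$ by $x_a\mapsto\alpha$, $x_b\mapsto\beta$, for either order of $a$ and $b$. The group $\Gamma$ acts on a simplicial complex $X$ whose triangles are the elements $g\in\Gamma$, whose edges are the cosets $gA_a$, and whose vertices are the cosets $gG_c$. All vertex links are isomorphic to $\mathcal L$. If the triangles are made hyperbolic with angles $\pi/4$, then $X$ is $\CAT(-1)$.

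We say that the vertex $gG_c$ has \emph{type} $c$, and that the edge $gA_a$ has \emph{letter} $a$. The letter of an edge is the type of the opposite vertex in any adjacent triangle.

\begin{proof}[Proof of Theorem \ref{main}(1)]
The action on $X$ is proper and cocompact, so $\Gamma$ is hyperbolic. Every edge can be prolonged by an edge at angle $\pi$, so $X$ is unbounded and $\Gamma$ is infinite. A group acting properly and cocompactly on a contractible, locally finite simplicial $2$-complex has property (T) provided that all vertex links are connected and the smallest positive eigenvalue of their normalized Laplacian exceeds $1/2$ \cite{Zuk,BS}. Proposition \ref{link} verifies this condition.
\end{proof}

\subsection{Weak geodesics}
With Euclidean equilateral triangles, $X$ is an $A_2$-complex in the sense of \cite{Par}, and $d$ is the analogue of the hexagonal metric used there. Its geodesics are not unique, and we handle parallel ones together. Similar sequences of simplices are used for systolic complexes in \cite{JS}.

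\begin{defi}
Let $v,v'$ be vertices with $n=d(v,v')\ge1$. A \emph{chain} from $v$ to $v'$ is a sequence $\sigma_0=\{v\},\sigma_1,\dots,\sigma_n=\{v'\}$ of vertices and edges with the following properties.
\begin{itemize}
\item Each vertex of $\sigma_i$ is at distance $i$ from $v$ and $n-i$ from $v'$.
\item If $\sigma_i$ or $\sigma_{i+1}$ is a vertex, then $\sigma_i\cup\sigma_{i+1}$ is a simplex.
\item If both are edges, there are $x\in\sigma_i$ and $x'\in\sigma_{i+1}$ such that $\sigma_i\cup\{x'\}$ and $\sigma_{i+1}\cup\{x\}$ are triangles. We call $xx'$ a \emph{diagonal}.
\end{itemize}
A term $\sigma_i=\{x\}$ is a \emph{corner}. It is \emph{taut} if, in the link of $x$, each vertex of $\sigma_{i-1}$ is at distance at least $3$ from each vertex of $\sigma_{i+1}$.
\end{defi}

\begin{lemm}
There is a chain from $v$ to $v'$ whose corners $\sigma_i$, $0<i<n$, are all taut.
\end{lemm}

\begin{proof}
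A geodesic edge path is a chain. Take a chain in which as many terms as possible are edges. Let $\sigma_i=\{x\}$ with $0<i<n$, and let $y\in\sigma_{i-1}$, $y'\in\sigma_{i+1}$. As $d(y,y')=2$, their distance in the link of $x$ is at least $2$. If it equals $2$, let $x^*$ be a common neighbour in that link. Then $x^*$ is at distance $i$ from $v$ and $n-i$ from $v'$, and $xx^*y$ and $xx^*y'$ are triangles. Replacing $\sigma_i$ by $\{x,x^*\}$ gives a chain with one more edge, a contradiction.
\end{proof}

Fix such a chain. Since $\mathcal L$ has girth at least $8$, we may choose neighbours $\sigma_{-1}$ of $v$ and $\sigma_{n+1}$ of $v'$ that make $\sigma_0$ and $\sigma_n$ taut as well. Let $c_0,\dots,c_r$ be the types of the successive corners among $\sigma_0,\dots,\sigma_n$. Let $c_{-1}$ and $c_{r+1}$ be the types of $\sigma_{-1}$ and $\sigma_{n+1}$.

Two successive corners are joined either by a \emph{bare edge} or by a \emph{ladder}, that is, a strip of triangles whose \emph{rungs} are the intermediate $\sigma_i$. The two added edges are also called bare. Choose a triangle containing each bare edge, and let $g_-$ and $g_+$ be those chosen for the two added edges. Following the successive triangles gives
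\begin{equation}\label{h}
h:=g_-^{-1}g_+=u_0\,L_1\,u_1\,L_2\cdots L_r\,u_r,\qquad u_l\in G_{c_l}.
\end{equation}
For a bare edge, $L_l$ is the empty product. For a ladder with $m+1$ rungs, $L_l$ is a product of $2m+1$ nontrivial elements of edge groups, one for each rung and each diagonal. Their letters form a word
\begin{equation}\label{ladder}
e_0\,d_1\,e_1\cdots d_m\,e_m,\qquad e_0=c_{l-1},\quad e_m=c_l .
\end{equation}
The letters $e_{i-1},d_i,e_i$ are pairwise distinct. Indeed, if $xx'$ is the diagonal, then $e_{i-1}$ is the type of $x'$, $e_i$ is the type of $x$, and $d_i$ is the third letter.

The \emph{entry letters} of $u_l$ are the two letters other than $c_l$ if a ladder precedes the corner, and the single letter $c_{l-1}$ if a bare edge precedes it. The \emph{exit letters} are defined in the same way from what follows the corner, with $c_{l+1}$ in place of $c_{l-1}$.

\begin{lemm}\label{opp}
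Let $\{a,b,c_l\}=\ZZ/3$.
\begin{enumerate}
\item If $a$ is an entry letter and $b$ an exit letter of $u_l$, then $u_l\notin A_bA_a$.
\item If $b$ is both an entry letter and an exit letter of $u_l$, then $u_l\notin A_aA_bA_a$.
\end{enumerate}
\end{lemm}

\begin{proof}
Identify the link of the corner with the coset graph of $G_{c_l}$, so that the incoming triangle is $1$ and the outgoing one is $u_l$. If $a$ is an entry letter, then the coset $A_b$ is a vertex of the previous term of the chain. If $b$ is an exit letter, then $u_lA_a$ is a vertex of the next term. By tautness they are not adjacent, which is (1). In case (2), the cosets $A_a$ and $u_lA_a$ are at distance at least $3$, which is the assertion.
\end{proof}

\subsection{The length of a chain}
From now on a \emph{word} is a sequence of letters in which consecutive letters differ. Each \emph{step} from a letter to the next has a sign $\pm1\in\ZZ/3$. An interior letter is a \emph{turn} if its two neighbours are equal, that is, if the sign changes there. Otherwise it is \emph{straight}. Put
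\[
\val(Y)=(\text{number of letters of }Y)-(\text{number of turns of }Y).
\]

Consider a ladder \eqref{ladder}. The two steps of $e_{i-1}d_ie_i$ have the same sign $\varepsilon_i$. For $\eta\in\{\pm1\}^m$, let $Y_\eta$ be the subsequence that keeps all the $e_i$, and keeps $d_i$ exactly when $\eta_i=\varepsilon_i$. Since $2\varepsilon_i=-\varepsilon_i$ in $\ZZ/3$, the steps of $Y_\eta$ between $e_{i-1}$ and $e_i$ have sign $\eta_i$. Therefore
\begin{equation}\label{valeta}
\val(Y_\eta)=m+1+\#\{i:\eta_i=\varepsilon_i\}-\#\{i:\eta_i\ne\eta_{i+1}\}.
\end{equation}
Call $\eta$ \emph{optimal} if it maximizes this number, and denote the maximum by $\val(L_l)$. If $m=0$, we let $\eta$ be a single sign, put $Y_\eta=e_0$ and $\val(L_l)=1$, and call both signs optimal.

\begin{lemm}\label{opt}
\begin{enumerate}
\item If a subsequence $Y$ of \eqref{ladder} is a word, then $\val(Y)\le\val(L_l)$. Equality holds only if $Y$ is the subsequence $Y_\eta$ for some optimal $\eta$.
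\item There is a greatest optimal $\eta$ for the coordinatewise order.
\item If $\eta$ is optimal, any two turns of $Y_\eta$ are at least three steps apart.
\end{enumerate}
\end{lemm}

\begin{proof}
We may assume $m\ge1$.

(1) A constant $\eta$ shows that $\val(L_l)\ge m+1$, so we may assume that $Y$ has at least two letters. Call the steps of $Y$ \emph{jumps}. Label each of the $2m$ steps of the ladder by the sign of the jump covering it. The steps before the beginning of $Y$ get the sign of the first jump, and those after its end get the sign of the last jump.

Give a step mass $1$ if its label is its own sign, and mass $1/2$ otherwise. Every jump covers mass at least $1$. Hence
\[
\val(Y)\le\Phi:=1+(\text{total mass})-(\text{number of changes of label}).
\]
Equality holds only if $Y$ runs from $e_0$ to $e_m$ and every jump covers mass exactly $1$.

Now maximize $\Phi$ over all labellings. Suppose that the two steps of $e_{i-1}d_ie_i$ have different labels. Giving both the label $\varepsilon_i$ increases the mass and does not increase the number of changes. So a maximizing labelling is constant on each such pair, and comes from some $\eta$. For that labelling, $\Phi$ equals \eqref{valeta}. This proves the inequality. In the equality case, starting from $e_0$, the jumps of mass $1$ are successively those of $Y_\eta$.

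(2) By \eqref{valeta}, $\val(Y_{\max(\eta,\eta')})+\val(Y_{\min(\eta,\eta')})\ge\val(Y_\eta)+\val(Y_{\eta'})$. So the maximum of two optimal vectors is optimal.

(3) If two successive turns were at most two steps apart, at most one diagonal would be kept between them. Reversing the signs $\eta_i$ between them would lose at most one diagonal and remove two sign changes. This would increase \eqref{valeta}.
\end{proof}

Put $\val(L_l)=0$ for a bare edge. The \emph{length} of the chain is
\[
D=2(r+1)+\sum_{l=1}^r\val(L_l).
\]
A ladder with $m+1$ rungs joins corners at distance $m+2$, and has value at least $m+1$. Hence
\begin{equation}\label{Dbound}
D\ge\max(n+2,\,4).
\end{equation}

\section{Construction of the representation}\label{s3}

\subsection{States}
A \emph{state} is one of the twelve bracketed words
\[
a\,[b]\,c\quad(\text{short}),\qquad c\,[bab]\,c\quad(\text{long}),\qquad \{a,b,c\}=\ZZ/3 .
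\]
The bracketed part is the \emph{body} of the state $T$. We write $\ell(T)=b$ for the first and last letter of the body, and $T^-,T^+$ for the letters to the left and right of it. These outer letters never occur in the body. We write
\[
T\to T'\quad\text{if}\quad \ell(T)=T'^-\ \text{ and }\ T^+=\ell(T').
\]

A path $T_1\to\dots\to T_j$ \emph{spells} the word made of $T_1^-$, the successive bodies, and $T_j^+$. The turns of this word are the middle letters of the long bodies. So a word with at least three letters is spelled by a path if and only if its turns are pairwise at least three steps apart and its second and penultimate letters are straight. The path is then unique.

The \emph{weight} of $T$ is $\omega(T)=t^is^j$. Here $i\in\{1,2\}$ is the number of straight letters in the body, and $j$ is the number of positive steps of $T$ that start in the body. The product of the weights along a path thus records the number of straight letters of the word spelled, and the number of its positive steps other than the first step.

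Attach to each state a function $\tau_T:G\to k$ as follows.
\begin{itemize}
\item If the body is $b$, project $G$ on $A_b=C$ by killing the other two factors, and apply $f_b$.
\item If the body is $bab$, map $G$ to $U$ by $x_a\mapsto\alpha$, $x_b\mapsto\beta$, $x_c\mapsto1$, and apply $\tau$.
\end{itemize}
Then $\tau_T(1)=0$. The function $\tau_T$ ignores the letters that do not occur in the body. It is left and right invariant under $A_e$ for each $e\ne\ell(T)$.

\subsection{The action of the free product}
The group $G$ acts on the right on functions $G\to k$, by $(F\cdot g)(g')=F(gg')$. Let $V_T$ be the span of the constants and of the functions $\tau_T\cdot g$. Its elements are right invariant under $A_e$ for $e\ne\ell(T)$. Its dimension is at most $3$ if $T$ is short, and at most $12$ if $T$ is long. So
\[
V=\bigoplus_TV_T\otimes_kk[s,t]
\]
is free of rank $N\le90$. For $F\in V_T$ and $y\in A_b$ put
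\begin{equation}\label{action}
F*y=F\cdot y+F(1)\sum_{T\to T'}\omega(T')\,(\tau_{T'}\cdot y-\tau_{T'}).
\end{equation}
The first term lies in the summand $T$, and the term indexed by $T'$ lies in the summand $T'$.

\begin{lemm}
Formula \eqref{action} defines a right action of each $A_b$ on $V$, hence of $G$.
\end{lemm}

\begin{proof}
If $T^+\ne b$, the sum vanishes and $A_b$ acts on $V_T$ by translation. Let $T^+=b$. Then $\ell(T)\neq b$, so $(F\cdot y)(1)=F(1)$. Each successor $T'$ has $T'^+\ne b$, so $A_b$ acts on $V_{T'}$ by translation. The claim now follows from
\[
(\tau_{T'}\cdot y-\tau_{T'})\cdot y'+(\tau_{T'}\cdot y'-\tau_{T'})=\tau_{T'}\cdot yy'-\tau_{T'} .\qedhere
\]
\end{proof}

Let $g=y_1\cdots y_M$, where each $y_m$ is a nontrivial element of an edge group and so has a letter. For an interval $I$ of indices, write $y_I$ for the product over $I$. Put
\[
\delta_T(m,m')=\tau_T(y_{[m,m')})-\tau_T(y_{(m,m')}).
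\]
Iterating \eqref{action}, we find for $F\in V_{T_0}$ that $F*g$ is the sum of $F\cdot g$ and of the terms
\begin{equation}\label{exp}
\prod_{i=1}^j\omega(T_i)\cdot F(y_{[1,m_1)})\cdot\prod_{i=1}^{j-1}\delta_{T_i}(m_i,m_{i+1})\cdot
\big(\tau_{T_j}\cdot y_{[m_j,M]}-\tau_{T_j}\cdot y_{(m_j,M]}\big).
\end{equation}
They are indexed by the paths $T_0\to\dots\to T_j$ with $j\ge1$, and by the \emph{times} $1\le m_1<\dots<m_j\le M$. The last factor lies in $V_{T_j}$, and its value at $1$ is $\delta_{T_j}(m_j,M+1)$. By left invariance, the term vanishes unless $y_{m_i}$ has letter $\ell(T_i)$ for every $i$.

\begin{lemm}\label{witness}
If $\delta_T(m,m')\ne0$, then the body of $T$ occurs as a subsequence of the letters of $y_m,\dots,y_{m'-1}$, starting at $y_m$.
\end{lemm}

\begin{proof}
The letter of $y_m$ is $\ell(T)$. Let the body be $bab$, and suppose that no letter $a$ is followed later by a letter $b$ in $y_{(m,m')}$. Then $y_{[m,m')}$ and $y_{(m,m')}$ both map into $BA\subset U$, where $\tau$ vanishes.
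\end{proof}

\subsection{The relations}

\begin{prop}\label{rel}
The action of $G$ factors through a representation $\rho:\Gamma\to\GL_N(k[s,t])$. For $u$ in a vertex group $G_c$ we have $\deg_t\rho(u)\le4$.
\end{prop}

\begin{proof}
Let $\{a,b,c\}=\ZZ/3$, and suppose that all the $y_m$ lie in $A_a\cup A_b$. We must show that $F*g$ depends only on the image of $g$ in $G_c\cong U$. This holds for $F\cdot g$, since $A_a*A_b$ acts on each $V_T$ through $G_c$, through $A_a$, through $A_b$, or trivially. For the same reason it holds for each $\tau_T\cdot g$.

Consider a nonzero term \eqref{exp}. Then $\ell(T_i)\in\{a,b\}$ for $1\le i\le j$. Let $1\le i<j$. By Lemma \ref{witness}, the body of $T_i$ involves only $a$ and $b$. Also $T_i^+=\ell(T_{i+1})\in\{a,b\}$. So $T_i$ is short and $T_i^-=c$. Then $\ell(T_{i-1})=c$, which forces $i=1$. Hence $j\le2$, and this gives the bound on the degree. We now fix the path and sum over the times.

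Suppose that $j=1$ and $\ell(T_0)=c$. Then $F(y_{[1,m_1)})=F(1)$, and the sum telescopes to $\omega(T_1)F(1)(\tau_{T_1}\cdot g-\tau_{T_1})$.

In the remaining cases we may assume that $\ell(T_{j-1})=a$ and $\ell(T_j)=b$. Then $b$ does not occur in the body of $T_{j-1}$, and $a$ does not occur in the body of $T_j$. Up to the weight, the value of the sum at $g'\in G$ is $J(f,f')$, where
\[
f'(\mu)=\tau_{T_j}(x_b(\mu)g'),\qquad
f(\lambda)=\begin{cases}F(x_a(\lambda))&\text{if }j=1,\\ F(1)f_a(\lambda)&\text{if }j=2.\end{cases}
\]
For $j=2$ we have used that the sum over $m_1$ telescopes. Both $f$ and $f'$ have degree one, by Proposition \ref{tests}(4) for long states and trivially for short ones. Lemma \ref{J} concludes.
\end{proof}

\section{Lengths for the action on the building}\label{s4}

\subsection{Main result}
Keep the chain and the notation of Section \ref{s2}. Let $T_0$ be the short state with $\ell(T_0)=c_0$ and $T_0^+=c_{-1}$, and let $\mathbf 1\in V_{T_0}$ be the constant function $1$. For $g\in\Gamma$ put
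\[
\Theta(g)=\sum_{T:\ \ell(T)=c_{r+1},\ T^+=c_r}(\mathbf 1*g)_T(1)\ \in k[s,t],
\]
where the subscript $T$ denotes the component in the summand $T$. This is a $k$-linear combination of the entries of $\rho(g)$.

\begin{theo}\label{key}
The polynomial $\Theta(h)$ has degree exactly $D$ in $t$.
\end{theo}

\subsection{Proof of Theorem \ref{key}}
In \eqref{h}, write each $u_l$ as a product of nontrivial elements of the two edge groups contained in $G_{c_l}$. Call the resulting interval of indices the $l$-th \emph{block}. We get $h=y_1\cdots y_M$. By \eqref{exp}, up to a constant, $\Theta(h)$ is the sum of the terms
\begin{equation}\label{terms}
\prod_{i=1}^j\omega(T_i)\,\delta_{T_i}(m_i,m_{i+1}),\qquad m_{j+1}=M+1,
\end{equation}
over all times and all paths $T_1\to\dots\to T_j$ that spell a word beginning with $c_0c_{-1}$ and ending with $c_{r+1}c_r$.

\subsubsection*{Step 1: the upper bound}
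Consider a nonzero term. By Lemma \ref{witness}, its bodies can be found one after the other as a subsequence of the letters of $y_1,\dots,y_M$, with the $i$-th body starting at $m_i$. Fix such a subsequence. The word spelled is then
\[
W=c_0\ Z_0\,Y_1\,Z_1\cdots Y_r\,Z_r\ c_r ,
\]
where $Z_l$ is taken from the $l$-th block and $Y_l$ from $L_l$. Any of these pieces may be empty. The degree in $t$ of the term is the number of straight letters of $W$.

The word $Z_l$ uses only two letters, so only its first and last letters can be straight in $W$. The piece $Y_l$ contains at most $\val(Y_l)\le\val(L_l)$ straight letters of $W$. Hence the degree is at most $D$.

\subsubsection*{Step 2: the terms of degree $D$}
Suppose that the degree is $D$. Then each $Z_l$ has at least two letters, and its first and last letters are straight. So $Z_l$ is preceded and followed by $c_l$. Two turns of $W$ are never adjacent, so $Z_l$ has two or three letters. It is therefore determined by the signs $\epsilon$ and $\epsilon'$ of the steps entering and leaving it. It has one internal step, of sign $\epsilon$, if $\epsilon=\epsilon'$. Otherwise it has two, of signs $\epsilon$ and $\epsilon'$.

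If $L_l$ is a bare edge, then $Z_{l-1}$ ends with $c_l$ and $Z_l$ begins with $c_{l-1}$. So the sign of the step between them is prescribed. The first and last steps of $W$ are prescribed too.

If $L_l$ is a ladder, Lemma \ref{opt} shows that $Y_l$ is the subsequence $Y_\eta$ for an optimal $\eta$, and its end letters are straight in $W$. The step entering $Y_l$ thus has sign $\eta_1$, and the step leaving it has sign $\eta_m$. When $m=0$ these two steps have a common sign, which we take as $\eta$.

So $W$ and its decomposition are determined by the family $\boldsymbol\eta$ of the optimal sign vectors of the ladders. Conversely, these rules define a word $W(\boldsymbol\eta)$ for any family of sign vectors. In it, each $Z_l$ begins with an entry letter and ends with an exit letter of $u_l$.

The number of positive steps of $W(\boldsymbol\eta)$ is a strictly increasing function of $\boldsymbol\eta$. Indeed, changing one sign from $-1$ to $+1$ replaces one or two negative steps by at least one positive step. The only other effect is on the steps entering or leaving the adjacent $Z_l$, which become positive, and inside these $Z_l$. But $Z_l$ contains one positive internal step unless $\epsilon=\epsilon'=-1$, in which case it contains none.

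Let $\boldsymbol\eta^*$ be the family of greatest optimal vectors, given by Lemma \ref{opt}(2), and put $W^*=W(\boldsymbol\eta^*)$. Its turns are the middle letters of the three-letter words $Z_l$, and the turns of the $Y_l$. Two turns in the same $Y_l$ are at least three steps apart by Lemma \ref{opt}(3). The same holds for turns in different pieces, because the end letters of each piece are straight. Hence $W^*$ is spelled by a path $T_1\to\dots\to T_j$, and each body lies in a single piece.

Let $t^Ds^E$ be the weight of this path. We have shown that a nonzero term of weight $t^Ds^E$ has this path, and that its times satisfy the following conditions:
\begin{itemize}
\item if the body of $T_i$ lies in $Y_l$, then $m_i$ is the position of its first letter in the ladder;
\item if the body of $T_i$ lies in $Z_l$, then $m_i$ lies in the $l$-th block.
\end{itemize}
So the coefficient of $t^Ds^E$ in $\Theta(h)$ is the sum of $\prod_i\delta_{T_i}(m_i,m_{i+1})$ over all such times.

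\subsubsection*{Step 3: this coefficient is not zero}
Let the body of $T_i$ lie in a ladder $L_l$. After its last letter and before $m_{i+1}$ there is at most one skipped diagonal or, if the body ends at the last rung, an initial part of the $l$-th block. None of these has letter $\ell(T_i)$, so by right invariance they do not affect $\delta_{T_i}$. A diagonal skipped inside a long body has the letter that is absent from the body, and is also ignored. Therefore $\delta_{T_i}(m_i,m_{i+1})$ equals
\[
f_b(\mu)\qquad\text{or}\qquad\tau\big(\beta(\mu)\alpha(\lambda)\beta(\nu)\big)-\tau\big(\alpha(\lambda)\beta(\nu)\big),
\]
with $\lambda,\mu,\nu\ne1$ independent of the other times. This is nonzero by Propositions \ref{tests} and \ref{link}(1).

Now let $T_i$ be the last state whose body lies in $Z_l$. If a ladder follows, or if $l=r$, then $m_{i+1}$ comes immediately after the $l$-th block. Otherwise $\ell(T_i)=c_{l+1}$, a letter that does not occur in the next block. In all cases we may replace $m_{i+1}$, in $\delta_{T_i}$, by the position just after the $l$-th block.

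The sum over the times therefore splits as a product, with one factor for each state in a ladder and one for each block.

If $Z_l=bab$, it is the body of one long state. The sum over its time telescopes to $\tau(u_l)$, where $G_{c_l}$ is identified with $U$ by $x_a\mapsto\alpha$, $x_b\mapsto\beta$. This is nonzero by Lemma \ref{opp}(2) and Proposition \ref{tests}(3).

If $Z_l=ab$, it consists of two short bodies. The sum over the first time telescopes, and we are left with $J(f_a,f_b)(u_l)$. This is nonzero by Lemma \ref{opp}(1) and Proposition \ref{tests}(2).

All factors are nonzero, so $t^Ds^E$ occurs in $\Theta(h)$. \qed

\subsection{Proof of Theorems \ref{main}(2) and \ref{metric}}
Let $v$ be the vertex $G_c$. Let $\gamma\notin G_c$, and choose a chain as above from $v$ to $\gamma v$. The triangles $g_-$ and $g_+$ contain $v$ and $\gamma v$, so $h=u^{-1}\gamma u'$ with $u,u'\in G_c$.

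Suppose that $\rho(\gamma)=1$. Then $\Theta(h)=\Theta(u^{-1}u')$. The element $u^{-1}u'$ can be written as a single block, so the argument of Step 1 bounds the degree of $\Theta(u^{-1}u')$ by $2$. This contradicts Theorem \ref{key} and \eqref{Dbound}. Hence $\ker\rho\subset G_c$ for every $c$. The intersection of the three vertex groups is the stabilizer of the base triangle, which is trivial. So $\rho$ is faithful. Restriction of scalars from $k$ to $\FF_p$ gives linearity over $\FF_p[s,t]$.

Let $n=d(v,\gamma v)$. For $n\ge1$, Theorem \ref{key}, \eqref{Dbound} and Proposition \ref{rel} give
\[
n+2\le\deg_t\rho(h)\le\deg_t\rho(\gamma)+8 .
\]
For $n=0$ the lower bound of Theorem \ref{metric} is trivial. Choosing a triangle on each edge of a geodesic from $v$ to $\gamma v$ writes $\gamma$ as a product of $n+1$ elements of vertex groups. Hence $\deg_t\rho(\gamma)\le4(n+1)$.

Finally, give $k(s)((1/t))$ the absolute value $e^{\deg_t}$, and let $o$ be the point of the building given by the standard norm. The difference between the largest and the smallest coordinate of the vector distance from $o$ to $go$ is $\deg_tg+\deg_tg^{-1}$. This is the Hilbert distance, which is bilipschitz equivalent to the Euclidean one. The last assertion of Theorem \ref{metric} follows. \qed

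\section{Finite covers}\label{s5}

\begin{proof}[Proof of Corollary \ref{coro}]
(1) Let $\Gamma(i)$ be the kernel of the reduction of $\rho$ modulo the ideal $(s,t)^i$. These normal subgroups have finite index, and their intersection is trivial since $\rho$ is faithful. Each quotient $\Gamma(1)/\Gamma(i)$ is a $p$-group.

(2) and (3). Fix $R>0$. Only finitely many elements of $\Gamma$ move some point of the base triangle by at most $R$. For large $i$, none of them except $1$ lies in $\Gamma(i)$. By normality, every nontrivial element of $\Gamma(i)$ then moves every point of $X$ by more than $R$. So $\Gamma(i)\backslash X$ is a compact, locally $\CAT(-1)$ complex of dimension two, with fundamental group $\Gamma(i)$ and injectivity radius at least $R/2$. It is simplicial when $R$ is large, and its links are described by Proposition \ref{link}.

In particular $\Gamma$ has virtual cohomological dimension at most $2$. An infinite Kazhdan lattice of $\Sp(n,1)$ or $F_4^{-20}$ has virtual cohomological dimension at least $7$, so it is not commensurable with $\Gamma$.
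\end{proof}

\end{document}
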